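# Localization in all dimensions and the large-$n$ limit of the $n$-dimensional kicked rotator

Claude

*Autonomous unpublished manuscript*

The quantum dynamics of a periodically kicked particle on the sphere $S^n$ is studied rigorously. For every kicking strength, and all periods outside a set of Hausdorff dimension zero, we prove exponential localization in angular momentum for every $n\ge2$. The decay rate in our bound depends neither on $n$ nor on the conserved quantum numbers. Hence there is no transition to free motion at finite $n$. We then treat the limit $n\to\infty$ uniformly in time. The ground state moves freely along a set of dimensions of density one. For almost every period, however, the first two excited levels become fully populated along infinitely many dimensions, while all higher levels stay empty. The periods for which level $k\ge2$ is reached form a set of Hausdorff dimension $4/(k+2)$.

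## I. INTRODUCTION

The kicked planar rotator is the standard example of classical diffusion being halted by quantum interference [1,2]. Junker, Karl and Leschke [3] generalized it to the sphere $S^n$. They observed localization numerically for $n\le26$, with no visible dependence on $n$, whereas their leading-order calculation for $n\to\infty$ gave free motion. They left open whether the change occurs at a finite $n$. The case $n=2$ describes kicked linear molecules, for which localization has been studied numerically and experimentally [4].

The rigorous results known to us concern planar models. Bourgain proved localization for weak kicks [5]. Recently Shi and Wen [6] treated all couplings in a nearest-neighbour version of the tangent model of [2], and Jian, Shi and Yan [7] did so for monotone potentials with quadratic phases. These results do not cover the sphere, where the kick has infinite range and a strength that varies with the angular momentum and with $n$.

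Here we answer the question of [3] for all $n\ge2$ and all kicking strengths. We also show that the free limit is not uniform in time, and determine how far it fails.

Several tools are borrowed. Section III uses Herman's subharmonicity argument [8]. Section IV uses Cramer's rule as in [9], and exponential weights and a two-interval argument as in [10]. Its use of Weyl sums for eigenphases follows [6], and its removal of double resonances by varying the period is as in [5,7]. The mechanism in Section V is the multiphoton Rabi oscillation known from anharmonic oscillators [11].

Section II defines the model and states the results. Section III shows that a planar comparison system has no ballistic transport. Section IV proves localization, and Section V deals with large $n$.

## II. THE MODEL

The one-kick evolution operator on $L^2(S^n)$, $n\ge2$, is

$$U=\exp\{i\hbar\tau\Delta/2I\}\exp\{-i\lambda\cos\Theta\}.\tag{1}$$

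Here $\tau$ is the period, $I$ the moment of inertia and $\Theta$ the polar angle. We fix $\lambda>0$ and vary $\alpha:=-\hbar\tau/4\pi I$, which matters only modulo 1. We write $e(x):=e^{2\pi ix}$, and $\|x\|_{\mathbb T}$ for the distance from $x$ to $\mathbb Z$.

In the basis $|\ell\mathcal M\rangle$ of spherical harmonics, the label $\mathcal M$ is conserved. It specifies a harmonic of some degree $m$ on $S^{n-1}$. Put $k:=\ell-m$ and $d:=n+2m$. The polar factor of $|\ell\mathcal M\rangle$ is $\sin^m\vartheta$ times the Gegenbauer polynomial of degree $k$ and index $(d-1)/2$. By the three-term recurrence, $U$ acts in this sector, up to a constant phase, as

$$U_d=DK,\qquad D=\operatorname{diag}e(\alpha h_k),\qquad h_k=k(k+d-1),\qquad K=e^{-iJ}\tag{2}$$

on $\ell^2(\mathbb N_0)$. The Jacobi matrix $J$ has zero diagonal and couplings $J(k-1,k)=b_k>0$, where

$$b_k^2=\frac{\lambda^2k(k+d-2)}{(2k+d-1)(2k+d-3)}=\frac{\lambda^2}4\left(1-\frac{(d-1)(d-3)}{(2k+d-1)(2k+d-3)}\right).\tag{3}$$

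Thus $b_k$ is monotone in $k$, with $b_k\le\lambda$ and $b_k^2\le\lambda^2k/d$.

**Theorem 1.** *For every $\lambda>0$ there are $\gamma>0$ and a set $\mathcal N$ of Hausdorff dimension zero with the following property. For each $\alpha\notin\mathcal N$ there is $A$ such that, for all $n\ge2$ and all $\mathcal M$,*

$$\sup_{t\in\mathbb Z}|\langle\ell\mathcal M|U^t|\ell'\mathcal M\rangle|\le e^{-\gamma|\ell-\ell'|}\quad\text{if}\quad|\ell-\ell'|\ge A\log^A(n+\ell+\ell'+2).\tag{4}$$

*Consequently $U$ has an eigenbasis decaying like $e^{-\gamma\ell}$, and every state of finite kinetic energy keeps a bounded energy for all times.*

For the ground state $|0\mathcal O\rangle$, where $m=0$, define

$$p_k(n,t):=|\langle k\mathcal O|U^t|0\mathcal O\rangle|^2,\qquad P_k(n):=\sup_{t\ge0}p_k(n,t).$$

Its kinetic energy is $E(n,t)=(\hbar^2/2I)\sum_kk(k+n-1)\,p_k(n,t)$.

**Theorem 2.** *Let $\lambda>0$.*

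*(a) For $\alpha\notin\mathcal N$, $\inf_tp_0(n,t)\to1$ along a set of $n$ of density one.*

*(b) For almost every $\alpha$,*

$$\limsup_{n\to\infty}P_1(n)=\limsup_{n\to\infty}P_2(n)=1,\qquad\lim_{n\to\infty}\sup_t\sum_{k\ge3}k^2p_k(n,t)=0.\tag{5}$$

*In particular $\limsup_{n\to\infty}n^{-1}\sup_tE(n,t)=\hbar^2/I$, whatever the value of $\lambda$.*

*(c) For each $k\ge2$, both $\{\alpha:\limsup_nP_k(n)>0\}$ and $\{\alpha:\limsup_nP_k(n)=1\}$ have Hausdorff dimension $4/(k+2)$.*

## III. THE PLANAR COMPARISON SYSTEM

On $\ell^2(\mathbb Z)$ let $X\delta_j=j\delta_j$ and $S\delta_j=\delta_{j+1}$. For $b\in[0,\lambda]$ and $y\in[0,1)$ set

$$W=W_y:=e(\alpha X^2+yX)K_0,\qquad K_0:=e^{-ib(S+S^*)},\qquad Q_T:=\frac{W^{-T}XW^T-X}T.$$

For $T>0$, $Q_T$ is the mean of $W^{-s}VW^s$ over $0\le s<T$, where $V:=W^*XW-X=-ib(S-S^*)$. The symbol $\mathbb E$ denotes the average over $y$, and also over $z$ on the unit circle when $z$ occurs.

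**Proposition 1.** *For every $q>0$ there is $T\ge1$ such that $\mathbb E\|Q_T\delta_0\|^2\le q^2$ for all $\alpha\in\mathbb R$ and $b\in[0,\lambda]$.*

### A. The asymptotic velocity

Fix $\alpha$ and $b$. Since $S^*W_yS=e(\alpha+y)W_{y+2\alpha}$, the family $Q_T$ is covariant, that is, it satisfies $S^*A_yS=A_{y+2\alpha}$. If $A$ is a bounded covariant family, possibly multiplied by a power of $W$, a shift of the summation index gives $\mathbb E\|A\delta_0\|^2=\mathbb E\|A^*\delta_0\|^2$. Hence $A\mapsto W^*AW$ is an isometry of covariant families in the norm $\|A\|_*:=(\mathbb E\|A\delta_0\|^2)^{1/2}$.

By the mean ergodic theorem, $Q_T$ converges in this norm as $T\to+\infty$, and $Q_{-T}=W^TQ_TW^{-T}$ has the same limit. Covariance and $\|Q_T\|\le2\lambda$ give strong convergence on $L^2(dy;\ell^2)$. The limit $Q$ is bounded, self-adjoint and covariant, and it commutes with $W$. As the isometry fixes the identity, $\mathbb E\langle\delta_0,Q\delta_0\rangle=\langle\delta_0,V\delta_0\rangle=0$.

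It suffices to prove $Q=0$. Indeed, $\|Q_T\|_*$ is continuous in $(\alpha,b)$, periodic in $\alpha$ and nonincreasing along $T=2^j$, so Dini's theorem supplies the uniformity.

Suppose $Q\ne0$. Since $Q$ has mean zero, there is $v>0$ such that the spectral projection $\Omega:=1(Q\ge2v)$ has $\omega:=\|\Omega\|_*^2>0$. The operators $W^{-T}XW^T/T=Q_T+X/T$ converge to $Q$ on finitely supported vectors, hence in the strong resolvent sense. Therefore

$$\epsilon(T):=\mathbb E\big\|1\big((X-j)/T<v\big)W^T\Omega\delta_j\big\|^2\to0\qquad(|T|\to\infty).\tag{6}$$

By covariance, $\epsilon(T)$ does not depend on $j$.

### B. A bound on the number of open channels

Let $P_-:=1(X\le0)$ and $P_+:=1-P_-$. For $0<\beta<1$ and $|z|=1$, consider the unitary operator

$$B:=(\beta-zW)(1-\beta zW)^{-1}.$$

For $0<\delta<1$ let $\Pi$ be the spectral projection of $P_-B^*P_+BP_-$ for $(1-\delta^2,1]$. We claim that

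$$\mathbb E\operatorname{tr}\Pi\le C_0/\log(1/\delta),\tag{7}$$

with $C_0$ independent of $\beta$ and $\delta$.

First restrict $S+S^*$ to $[-L,L]$, and call the resulting kick $K_L$. On the range of $P_-$,

$$\det(P_-BP_-)=\frac{\det\big(P_+(1-\beta zW)+P_-(\beta-zW)\big)}{\det(1-\beta zW)}.$$

The logarithm of the modulus of the denominator has mean zero in $z$. In the numerator substitute $e(y)=u^2$ and $z=z'/u$, which preserves the uniform measure. Then multiply each row with $X\le0$ by $u^{1-2X}$. The matrix becomes

$$P_+\big(1-\beta z'u^{2X-1}e(\alpha X^2)K_L\big)+P_-\big(\beta u^{1-2X}-z'e(\alpha X^2)K_L\big).$$

This is a polynomial in $u$, and at $u=0$ its determinant has modulus $|\det P_-K_LP_-|$. Subharmonicity yields

$$\mathbb E\log|\det P_-BP_-|\ge\log|\det P_-K_LP_-|=\tfrac12\log\det(1-H_L^*H_L),\tag{8}$$

where $H_L:=P_+K_LP_-$.

The exponential series shows that $H_L\to H:=P_+K_0P_-$ in Hilbert–Schmidt norm. Moreover

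$$P_-K_0P_-=(P_-e^{-ibS}P_-)(P_-e^{-ibS^*}P_-)$$

is invertible, because each triangular factor is inverted by $b\mapsto-b$. Thus $\|H\|<1$, and the right side of (8) has a finite limit $-C_0$.

The contraction $P_-BP_-$ has at most $-\log|\det P_-BP_-|/\log(1/\delta)$ singular values below $\delta$, and their number is $\operatorname{tr}\Pi$. This number is lower semicontinuous under the strong limit $L\to\infty$. Fatou's lemma now gives (7).

### C. Vanishing of the velocity

Let $\chi:=1(1\le X\le N)$. Fix $\xi>0$, put $1-\beta^2=\xi/N$, and define

$$F:=\sqrt{1-\beta^2}\sum_{s\ge0}\beta^s(zW)^{-s}\Omega\chi.$$

Summing geometric series gives

$$BF=-\sqrt{1-\beta^2}\sum_{s\ge0}\beta^s(zW)^{s+1}\Omega\chi,\qquad F^*F=\sum_{s\in\mathbb Z}\beta^{|s|}z^s\chi W^s\Omega\chi.$$

We apply Parseval's identity in $z$. Each of the $N$ columns is bounded by 1 when $|s|<N/v$, and by (6) otherwise. With $\|\cdot\|_2$ the Hilbert–Schmidt norm, this gives, as $N\to\infty$,

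$$\mathbb E\|F\|_2^2=\omega N,\qquad\mathbb E\|F^*F\|_2^2\le\Big(\frac2v+o(1)\Big)N^2,$$

$$\mathbb E\big(\|P_+F\|_2^2+\|P_-BF\|_2^2\big)\le\Big(\frac{2\xi}v+o(1)\Big)N.$$

Now decompose $F=P_+F+\Pi F+(P_--\Pi)F$. We have

$$\|\Pi F\|_2^2\le(\operatorname{tr}\Pi)^{1/2}\|F^*F\|_2,\qquad\delta\|(P_--\Pi)F\|_2\le\|P_-BF\|_2+\|P_+F\|_2.$$

Averaging, using (7), dividing by $N$ and letting $N\to\infty$, we obtain

$$\omega\le(1+2\delta^{-2})\frac{2\xi}v+\left(\frac{2C_0}{v\log(1/\delta)}\right)^{1/2}.$$

Letting $\xi\to0$ and then $\delta\to0$ gives $\omega=0$, a contradiction. This proves Proposition 1.

## IV. THE QUANTUM DYNAMICS FOR FINITE $n$

Assume that $\alpha$ is Diophantine: $\|j\alpha\|_{\mathbb T}\ge cj^{-\nu}$ for some $c,\nu>0$ and all $j\ge1$. The other $\alpha$ form a set of Hausdorff dimension zero, which we include in $\mathcal N$.

For an interval $\Lambda\subset\mathbb N_0$ of $N$ sites let $U_\Lambda:=D_\Lambda e^{-iJ_\Lambda}$. All estimates in this Section are uniform in $d$ and in the position of $\Lambda$.

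### A. Freezing the coupling

Consider a functional $\Phi$ of finite chains with arbitrary phases and with couplings in $[0,\lambda]$. Assume that it is additive over decoupled pieces, is bounded by $C_\Phi$ times the length, and changes by at most $C_\Phi\sum_k|b_k-b_k'|$ when the couplings change. Let $\Phi_L(x,y,b)$ be its value on the chain with phases $e(x+ys+\alpha s^2)$, $0\le s<L$, and constant coupling $b$. With $y_k:=\alpha(2k+d-1)$ we have

$$\Phi(\Lambda)=\frac1L\sum_{[k,k+L)\subset\Lambda}\Phi_L(\alpha h_k,y_k,b_{k+1})+O\big(C_\Phi(N/L+L)\big).\tag{9}$$

To see this, cut every $L$-th bond, at cost $O(C_\Phi(N/L+1))$. Discard the two incomplete blocks and make the coupling constant in each remaining block. Since $b_k$ is monotone and bounded, this costs $O(C_\Phi L)$ in total. Finally, average over the $L$ choices of cuts.

### B. The determinant

Weyl's inequality [12] provides $\sigma_1>0$ such that

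$$\Big|\sum_ke(p\alpha k^2+\theta k)\Big|\le Cp^CN^{1-\sigma_1}$$

for all $p\ge1$, all $\theta$ and all intervals of length at most $N$.

Apply (9) to $\Phi=\operatorname{tr}U_\Lambda^p$, for which $C_\Phi=O(p)$. Here $\Phi_L=e(px)\sum_{j=0}^{pL}c_j(b)e(jy)$, with $|c_j|\le L$ and $|c_j'|\le2pL$. Summation by parts, using the monotonicity of $b_k$, gives

$$|\operatorname{tr}U_\Lambda^p|\le Cp^C\big(N/L+L+LN^{1-\sigma_1}\big).$$

Take $L=\lceil N^{\sigma_1/2}\rceil$. By the Erdős–Turán inequality [12] there is $\sigma>0$, with $1/\sigma\in\mathbb N$, such that the number of eigenphases in any arc differs from its uniform value by $O(N^{1-2\sigma})$.

For $|\zeta|=1$, the function $\max\{\log|\zeta-e^{i\theta}|,-N^\sigma\}$ of $\theta$ has nonnegative mean and variation $O(N^\sigma)$. Integration by parts therefore shows that

$$\operatorname{dist}(\zeta,\operatorname{spec}U_\Lambda)\ge e^{-N^\sigma}\quad\Longrightarrow\quad\log|\det(\zeta-U_\Lambda)|\ge-CN^{1-\sigma}.\tag{10}$$

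### C. The minors

Put $q:=1/200$ and take $T$ from Proposition 1. In this subsection $U$ stands for $U_\Lambda$, and $Q_T$ is formed with $U$ in place of $W$. Let

$$Y:=\frac1T\sum_{s=0}^{T-1}(U^{-s}XU^s-X).$$

Then $\|Y\|\le2\lambda T$ and $[X+Y,U]=UQ_T$. Set $Z:=e^{\eta Y}e^{\eta X}$. Conjugation by $e^{\eta X}$ only multiplies the entries of $J$ by $e^{\pm\eta}$, so

$$\Xi:=ZUZ^{-1}-U=\eta UQ_T+O(\eta^2)$$

in operator norm, with a constant depending only on $\lambda$ and $T$. Fix $\eta=\eta(\lambda)>0$ so small that the remainder is at most $q\eta$, for both $\eta$ and $-\eta$. Put $\kappa:=q\eta$.

The norm of the adjugate of an $N\times N$ matrix $M$ is the product of its $N-1$ largest singular values. Since $s\le e^{(s^2-1)/2}$,

$$\|\operatorname{adj}M\|\le\exp\tfrac12\big(\|M\|_2^2-N+1\big).$$

For $|\zeta|=e^\kappa$ write $\zeta-ZUZ^{-1}=(\zeta-U)(1-\mathcal A)$, where $\mathcal A:=(\zeta-U)^{-1}\Xi$. We obtain

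$$\|Z\operatorname{adj}(\zeta-U)Z^{-1}\|\le\frac{e^{1/2}}\kappa e^{\Phi},\qquad\Phi:=\log|\det(\zeta-U)|-\operatorname{Re}\operatorname{tr}\mathcal A+\tfrac12\|\mathcal A\|_2^2.\tag{11}$$

This $\Phi$ satisfies the assumptions of Section IV A with $C_\Phi$ depending only on $\lambda$. Indeed, $X$ enters only through $[X,J]$ and $e^{\eta X}Je^{-\eta X}$. All remaining operations are products, exponentials and resolvents at distance at least $\kappa$ from the spectrum, and these are Lipschitz in trace norm.

Multiplying $D$ by $e(x)$ has the same effect on $\Phi$ as rotating $\zeta$. Expanding $(\zeta-U)^{-1}$ in powers of $\zeta^{-1}$ gives

$$\int_0^1\Phi_L\,dx=\kappa L+\frac{\|\Xi\|_2^2}{2(e^{2\kappa}-1)}\le\kappa L+\frac{\|\Xi\|_2^2}{4\kappa}.$$

Far from the ends of the frozen chain, the columns of $Q_T$ approach those of Section III, uniformly in $y$ and $b$. For large $L$, Proposition 1 thus gives $\mathbb E\|\Xi\|_2^2\le9q^2\eta^2L$. Hence $\iint\Phi_L\,dx\,dy\le4q\eta L$.

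The points $(\alpha h_k,y_k)$ form an orbit of the skew shift $(x,y)\mapsto(x+y+\alpha,y+2\alpha)$, which is uniquely ergodic [13]. Orbit averages of $\Phi_L$ therefore converge uniformly in the starting point, in $b$ and in $\zeta$. Split the sum in (9) into stretches of a fixed large length. By monotonicity, $b_k$ is nearly constant on all but boundedly many of them. Choosing first $L$ and then $N$ large, we get $\Phi(\Lambda)\le5q\eta N=\eta N/40$.

The maximum principle extends the resulting bound (11) to $|\zeta|=1$. We use it for both signs of $\eta$, remove the bounded factors $e^{\pm\eta Y}$, and apply Cramer's rule with (10). For large $N$ and $|\zeta|=1$ this yields

$$\operatorname{dist}(\zeta,\operatorname{spec}U_\Lambda)\ge e^{-N^\sigma}\quad\Longrightarrow\quad|(\zeta-U_\Lambda)^{-1}(i,j)|\le e^{-\eta|i-j|+\eta N/20}.\tag{12}$$

### D. Proof of Theorem 1

Let $k<k'$, $r:=k'-k$ and $M:=d+k+k'+2=n+\ell+\ell'+2$. Let $\Lambda$ and $\Lambda'$ consist of the sites within distance $r/3$ of $k$ and $k'$, respectively. Call $\alpha$ *doubly resonant* for $(d,k,k')$ if the spectra of $U_\Lambda$ and $U_{\Lambda'}$ are within $2e^{-(r/3)^\sigma}$ of each other.

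The eigenphases can be labelled analytically in $\alpha$. Their derivatives are $2\pi\sum_ih_i|u(i)|^2$, where $u$ is the normalized eigenvector. So an eigenphase of $\Lambda'$ minus one of $\Lambda$ has derivative between $2\pi$ and $CM^2$. The doubly resonant $\alpha\in[0,1]$ thus lie in at most $CM^4$ intervals of length $Ce^{-(r/3)^\sigma}$.

Restrict to triples with $r\ge(\log M)^{2/\sigma}$. For every $s>0$, the $s$-th powers of all these lengths have sum at most

$$C\sum_MM^6e^{-s3^{-\sigma}\log^2M}<\infty.$$

Hence the $\alpha$ that are doubly resonant for infinitely many such triples form a set of dimension zero. We add these sets to $\mathcal N$ for all $\sigma\in\{1,\frac12,\frac13,\dots\}$. For $\alpha\notin\mathcal N$ and $A$ large, the condition in (4) excludes double resonance and makes $r$ as large as we need.

Let $\Gamma$ be the change in the evolution operator when the bonds leaving $\Lambda$ are cut, and let $c$ run over the midpoints of these one or two bonds. Only paths through a cut bond contribute to the exponential series for $\Gamma$. Therefore

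$$|\Gamma(i,l)|\le C\sum_ce^{-\eta|i-c|-\eta|l-c|}.\tag{13}$$

Let $(u_j,\zeta_j)$ be an orthonormal eigenbasis of $U_{[0,N']}$, with $N'$ much larger than $k'$. For each $j$, (12) applies at $\zeta_j$ to at least one of $\Lambda,\Lambda'$. If it applies to $\Lambda$, then $(\zeta_j-U_\Lambda)1_\Lambda u_j=1_\Lambda\Gamma u_j$ gives

$$|u_j(k)|\le Cr\,e^{-\eta(1/3-1/20)r}\sum_{c,l}e^{-\eta|l-c|}|u_j(l)|.$$

Otherwise the corresponding bound holds at $k'$. Since $\sum_j|u_j(l)||u_j(l')|\le1$ for all $l,l'$, we conclude for large $r$ that

$$\sum_j|u_j(k)||u_j(k')|\le e^{-\eta r/4}.$$

Letting $N'\to\infty$ proves (4) with $\gamma=\eta/4$.

By (4), the orbit of each basis vector is precompact, so the spectrum is pure point. Eigenprojections are Cesàro limits of $\zeta^{-t}U^t$ and obey (4) as well. Orthonormalizing their columns gives the stated eigenbasis.

Finally, decompose $\ell+1$ dyadically. The blocks of $U^t$ between equal or adjacent ranges have norm at most 1. By (4), the other blocks are exponentially small in the larger $\ell$, uniformly in $t$ and $\mathcal M$. Thus $U^t$ is bounded on every Sobolev space, uniformly in $t$. This completes the proof.

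## V. THE LARGE $n$ LIMIT

Now $d=n$ and $\psi(t):=U_n^t\delta_0$. Let $R:=\lfloor\exp\sqrt{\log n}\rfloor$, which is $n^{o(1)}$ but exceeds every power of $\log n$. Write $\mathcal U=DK$ for the truncation $U_{[0,R]}$. By (3), $\|K-1\|\le n^{-1/2+o(1)}$. Fix $0<\varepsilon<1/20$ and put $\rho:=n^{1/2-2\varepsilon}$.

### A. Reduction to finitely many levels

Let $\alpha\notin\mathcal N$. By Theorem 1, the part of $\psi(t)$ beyond $R/2$ is $O(n^{-\infty})$, meaning smaller than every power of $n$. This is uniform in $t$, and remains true with the weight $k^2$. With (13) we get, for $\varphi(t):=1_{[0,R]}\psi(t)$,

$$\|\psi(t+s)-\mathcal U^s\varphi(t)\|\le(1+|s|)\,O(n^{-\infty}).\tag{14}$$

Let $\mathcal S$ be a spectral subspace of $\mathcal U$ whose eigenvalues are at distance at least $n^{-C}$ from the others. Choose a smooth $f$ on the circle which is 0 on the former and 1 on the latter, with $\sum_s(1+|s|)|\hat f(s)|$ bounded by a power of $n$. By (14), $f(U_n)\psi(t)=f(\mathcal U)\varphi(t)+O(n^{-\infty})$. The norm of the left side is independent of $t$. Hence

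$$\sup_t\operatorname{dist}(\psi(t),\mathcal S)\le\operatorname{dist}(\delta_0,\mathcal S)+O(n^{-\infty}).\tag{15}$$

Call $n$ *nonresonant* if $\|\alpha h_k\|_{\mathbb T}\ge n^{-3\varepsilon}$ for $1\le k\le R$. Then $\mathcal U$ has an isolated eigenvalue near 1 with eigenvector $\delta_0+O(n^{-1/2+4\varepsilon})$. By (15), $\psi(t)$ stays within $O(n^{-\varepsilon})$ of $\mathbb C\delta_0$ for all $t$.

If $n,n+j\in[N,2N]$ both violate the condition for the same $k$, then $\|\alpha kj\|_{\mathbb T}\le2N^{-3\varepsilon}$. This forces $kj\ge c'N^{3\varepsilon/\nu}$. Summing over $k\le N^{o(1)}$, we find only $o(N)$ resonant $n$ in $[N,2N]$. This proves Theorem 2(a).

### B. Isolated resonances

Call a triple $(n,k,p)$ with $1\le k\le R$ and $p\in\mathbb Z$ *isolated* if $\alpha_0:=p/h_k$ satisfies $\|\alpha_0h_i\|_{\mathbb T}\ge n^{-\varepsilon}$ for all $i\in[1,R]\setminus\{k\}$. Its *window* is the interval $|\alpha-\alpha_0|\le n^{-1-3\varepsilon}$. Within the window, each $\alpha h_i$ differs from $\alpha_0h_i$ by at most $n^{-2\varepsilon}$.

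The identity $kh_i-ih_k=ik(i-k)$ implies, for Diophantine $\alpha$ and distinct $i,k\in[1,R]$,

$$\|\alpha h_i\|_{\mathbb T}+\|\alpha h_k\|_{\mathbb T}\ge R^{-1}\|\alpha ik(i-k)\|_{\mathbb T}\ge n^{-o(1)}.$$

So if $n$ is large and $|\alpha h_k-p|<n^{-3\varepsilon}$, then $(n,k,p)$ is isolated and $\alpha$ lies in its window.

Now let $\alpha$ be any point in the window of an isolated triple, with $n$ large. Replace the entry $D_k$ by $-D_k$, and call the new diagonal $\tilde D$. The unitary $\tilde DK$ has a simple eigenvalue $e^{i\theta_0}$ within $n^{-1/2+o(1)}$ of 1. Its unit eigenvector $u$ satisfies

$$(e^{i\theta_0}/\tilde D_i-1)\,u(i)=\big((K-1)u\big)(i).\tag{16}$$

For $i\neq0$ the factor on the left has modulus at least $n^{-\varepsilon}$. On the other hand, $\|\rho^X(K-1)\rho^{-X}\|\le n^{-2\varepsilon+o(1)}$. Hence $\|\rho^Xu\|\le2$.

Replacing $D_0$ by $-D_0$ instead gives an eigenvalue $e^{i\theta_k}$ near $D_k$, with a unit eigenvector $v$ such that $\|\rho^{|X-k|}v\|\le2$. We take both angles near 0, and fix the phases so that $u=\delta_0+O(\rho^{-1})$ and $v=\delta_k+O(\rho^{-1})$. Undoing the sign changes gives

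$$\mathcal Uu=e^{i\theta_0}u+c\,\delta_k,\qquad\mathcal Uv=e^{i\theta_k}v+c'\delta_0,\qquad|c|,|c'|\le4\rho^{-k},\tag{17}$$

where $c=-2e^{i\theta_0}u(k)$.

Let $g(\alpha):=\theta_k-\theta_0$ be the detuning. The derivative formula of Section IV D gives

$$g'(\alpha)=2\pi h_k+O(h_R\rho^{-2})=2\pi h_k(1+o(1)).\tag{18}$$

Equation (16) at site 0 and its analogue for $v$ at site $k$ give $g(\alpha_0)=O(n^{-1+3\varepsilon})$. So $g$ has exactly one zero $\alpha_*$ in the window.

### C. The levels that are not reached

Let $\alpha\notin\mathcal N$ lie in such a window. Then $\mathcal U$ has exactly two eigenvalues within $O(n^{-2\varepsilon})$ of 1, and the others are at distance at least $n^{-\varepsilon}$ from them. Their spectral subspace is within $O(\rho^{-1})$ of $\operatorname{span}(\delta_0,\delta_k)$. By (15), so is $\psi(t)$ for all $t$.

Fix $k_0\ge2$ and take $\varepsilon$ small in terms of $k_0$. Suppose that $k\ge k_0$ and $|g(\alpha)|\ge n^\varepsilon\rho^{-k_0}$. By (17), the two eigenvalues lie within $4\rho^{-k_0}$ of $e^{i\theta_0}$ and $e^{i\theta_k}$, respectively. The first one then has an eigenvector $u+O(n^{-\varepsilon})$. Applying (15) to this eigenvector keeps $\psi(t)$ within $O(n^{-\varepsilon})$ of $\mathbb C\delta_0$.

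Combining these cases with the nonresonant one, we obtain

$$\sup_t\sum_{i\ge k_0}i^2p_i(n,t)=O(R^2n^{-2\varepsilon})\to0,\tag{19}$$

unless $\alpha$ lies in infinitely many of the intervals $\{|g|<n^\varepsilon\rho^{-k_0}\}$ belonging to isolated triples with $k\ge k_0$.

By (18) these intervals have length $O(n^{-1-k_0/2+(2k_0+1)\varepsilon})$. For each $n$, at most $n^{1+o(1)}$ of them meet $[0,1]$. So the excepted $\alpha$ form a set of dimension at most

$$\frac2{1+k_0/2-(2k_0+1)\varepsilon}.$$

As $\varepsilon$ is arbitrary, the set where the left side of (19) does not tend to zero has dimension at most $4/(k_0+2)$. This is the upper bound in Theorem 2(c). For $k_0=3$ that set is null, which proves the last statement in (5).

### D. The levels that are reached

Fix $k\ge1$ and $\varepsilon<\min\{1/20,1/(2k+3)\}$. Define rational functions of $w$ by

$$x_0:=1,\qquad(w^{i(k-i)}-1)\,x_i=\sum_{j<i}\frac{x_j}{(i-j)!}\quad(0<i<k),\qquad f_k:=\sum_{j<k}\frac{x_j}{(k-j)!}.$$

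Since $f_k\to1/k!$ as $w\to\infty$, $f_k$ has finitely many zeros. Let $\mathcal J$ be a compact interval containing no zero of $f_k(e(\cdot))$ and no rational number with denominator at most $(k+1)^2$. The interiors of countably many such intervals cover all but a discrete set.

Consider the isolated triples with this $k$ for which $\alpha_0=a/(n+k-1)\in\mathcal J$, $a\in\mathbb Z$. Put $w:=e(\alpha_0)$, and let $|\alpha-\alpha_0|\le2n^{-3/2}$. Then $D_i=w^{i(i-k)}+o(1)$ for $i\le k+1$. With $\mu:=-\mathrm i\lambda/\sqrt n$, (3) gives, for $j\le i\le k+1$,

$$K(i,j)=\frac{\mu^{i-j}}{(i-j)!}\sqrt{\frac{i!}{j!}}\,\big(1+O(1/n)\big).$$

In (16), the sites $j\ge i$ contribute $O(n^{-1+3\varepsilon}\rho^{-i})=o(n^{-i/2})$ for $i\le k$. Induction therefore gives $u(i)=\mu^i\sqrt{i!}\,(x_i+o(1))$ for $i<k$. At $i=k$ the left factor in (16) tends to $-2$, so

$$c=\mu^k\sqrt{k!}\,\big(f_k(w)+o(1)\big),\qquad|c|\asymp n^{-k/2}.\tag{20}$$

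The factors in (16) at site 1, and in its analogue for $v$ at sites $k\pm1$, are bounded away from zero. Hence $u(1)$ and $v(k\pm1)$ are $O(n^{-1/2})$. Inserting this into the equations at sites 0 and $k$ improves the earlier estimate to $g(\alpha_0)=O(1/n)$. By (18),

$$|\alpha_*-\alpha_0|\le Cn^{-2}.\tag{21}$$

Now suppose $|\alpha-\alpha_*|\le\delta n^{-1-k/2}$ with $0<\delta<1$, so that $|g|\le C\delta|c|$. Substituting (17) into $\langle\mathcal Uu,\mathcal Uv\rangle=\langle u,v\rangle$ gives $c'=-\bar c\,(1+o(1))$. Up to errors of norm $(C\delta+o(1))|c|$, the operator $e^{-i\theta_0}\mathcal U$ therefore acts as

$$u\mapsto u+cv,\qquad v\mapsto v-\bar cu.$$

To the same accuracy, this is a rotation through the angle $|c|$. Since $\mathcal U$ is unitary, the errors at most add up. After $t=\lfloor\pi/(2|c|)\rfloor$ kicks, $|\langle\delta_k,\mathcal U^t\delta_0\rangle|\ge1-C\delta-o(1)$. This time is polynomial in $n$, so for $\alpha\notin\mathcal N$, (14) gives

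$$|\alpha-\alpha_*|\le\delta n^{-1-k/2}\quad\Longrightarrow\quad P_k(n)\ge1-C\delta-o(1).\tag{22}$$

It remains to find how often this happens. Let $\alpha$ be Diophantine and interior to $\mathcal J$. By Dirichlet's theorem, $|\alpha-a/(n+k-1)|<(n+k-1)^{-2}$ for infinitely many pairs $(n,a)$. For large $n$ the corresponding triples are isolated, by Section V B. With (21), almost every point of $\mathcal J$ therefore lies in infinitely many of the intervals

$$|\alpha-\alpha_*|\le C'n^{-2}.\tag{23}$$

For $k=1$, (22) and (23) give $\limsup_nP_1(n)=1$ at once.

For $k=2$ we use Cassels' lemma [14]: if the radii of a sequence of intervals tend to zero, multiplying them by a constant does not change the measure of the limsup set. So (22) applies infinitely often for almost every $\alpha\in\mathcal J$ and each $\delta=1/j$. Hence $\limsup_nP_2(n)=1$ almost everywhere. This completes (5), and the statement about the energy follows from (5) and the formula for $E(n,t)$.

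For $k\ge2$ we use the mass transference principle [15]. It states the following for $0<s<1$ and $r_i\to0$. If the limsup of the intervals with centres $x_i$ and radii $r_i^s$ has full measure in $\mathcal J$, then the limsup of those with radii $r_i$ has Hausdorff dimension at least $s$.

Take the centres $\alpha_*$, the radii $n^{-1-k/2}/\log n$, and any $s<4/(k+2)$. The hypothesis follows from (23). By (22), every point of the resulting limsup set outside $\mathcal N$ has $\limsup_nP_k(n)=1$. This gives the lower bound in (c) and completes the proof of Theorem 2.

## VI. CONCLUDING REMARKS

Outside a zero-dimensional set of periods, the kicked rotator on $S^n$ is localized for every $n\ge2$ and every kicking strength. One bound on the localization length serves all dimensions and all sectors. The free limit of [3] arises because the couplings (3) are small for $k\ll n$, while the localized tail at larger $k$ keeps a finite length.

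For all times, the limit is decided by arithmetic. The coupling of the ground state to level $k$ is of order $n^{-k/2}$. For a typical period, the smallest detunings are of order $n^{-1}$, up to factors $n^{o(1)}$. The two balance at $k=2$, which explains (5).

Our rate $\gamma$ is not explicit. We have not shown that the exact localization length is the same for all $n$, nor that it equals the classical diffusion constant, as the numerical data of [3] suggest. The joint limit with $\lambda^2/n$ fixed also remains open.

## REFERENCES

[1] G. Casati, B.V. Chirikov, F.M. Izrailev and J. Ford, Lecture Notes in Physics **93** (Springer, Berlin, 1979), p. 334.

[2] S. Fishman, D.R. Grempel and R.E. Prange, Phys. Rev. Lett. **49**, 509 (1982).

[3] G. Junker, H. Karl and H. Leschke, *Classical and quantum dynamics of the n-dimensional kicked rotator*, arXiv:chao-dyn/9508009.

[4] J. Floß, S. Fishman and I.Sh. Averbukh, arXiv:1305.5995. M. Bitter and V. Milner, arXiv:1603.06918.

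[5] J. Bourgain, Ann. Math. **156**, 249 (2002). For an almost-everywhere version at weak kicks, see S. Jitomirskaya, arXiv:math-ph/0304044, Section 8.

[6] Y. Shi and L. Wen, *All coupling Anderson localization in the quantum kicked rotor model*, arXiv:2611.18320.

[7] W. Jian, Y. Shi and D. Yan, *All coupling localization for quadratic skew-shift Schrödinger operators*, arXiv:2612.36474.

[8] M. Herman, Comment. Math. Helv. **58**, 453 (1983). For unitary models with a linear phase, see also C. Cedzich and A.H. Werner, arXiv:1906.11931.

[9] S. Jitomirskaya, Ann. Math. **150**, 1159 (1999). J. Bourgain and M. Goldstein, Ann. Math. **152**, 835 (2000).

[10] J.M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973). H. von Dreifus and A. Klein, Commun. Math. Phys. **124**, 285 (1989).

[11] D.M. Larsen and N. Bloembergen, Opt. Commun. **17**, 254 (1976).

[12] L. Kuipers and H. Niederreiter, *Uniform Distribution of Sequences* (Wiley, New York, 1974).

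[13] H. Furstenberg, Amer. J. Math. **83**, 573 (1961).

[14] J.W.S. Cassels, Proc. Cambridge Philos. Soc. **46**, 209 (1950).

[15] V. Beresnevich and S. Velani, Ann. Math. **164**, 971 (2006).
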